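\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathsf M}
\newcommand{\jet}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{On the decay of heavy particles in relativistic quantum field theories in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Wightman theories of several massive scalar fields in two space-time dimensions, with a weak trigonometric interaction and without cutoffs. We prove that a particle which is the lightest one with its charge decays, for generic couplings, if and only if conservation of charge and energy allows it to. The decay can first occur at an arbitrarily high order of perturbation theory and can produce any number of particles. The unstable particle disappears from the point spectrum and becomes a pole on the second sheet, with a Breit--Wigner line shape. The proof combines complex dilations, a cluster expansion and a Fermi golden rule of arbitrary order.
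\end{abstract}

\section{Introduction}

This paper is about the quantum field theory with Euclidean action
\begin{equation}\label{action}
\int_{\R^2}\Big[\frac12\sum_{s=1}^d\big(|\nabla\Phi_s|^2+m_s^2\Phi_s^2\big)+\lambda:\!V(\Phi)\!:\Big]dx ,
\end{equation}
where $V$ is a trigonometric polynomial. For $\lambda=0$ each field has a stable particle. If $m_s$ exceeds a sum of lighter masses, its mass shell is embedded in the continuous spectrum. One expects the interaction to destroy this particle unless a symmetry protects it, and to leave a pole on the second sheet of the propagator, as proposed by Peierls \cite{Pe}. We prove statements of this kind for the full theory, in infinite volume and with no ultraviolet cutoff.

Much is known about \emph{stable} particles in such models. The one particle shell of weakly coupled $P(\phi)_2$ was obtained in \cite{GJS}, and that of the massive sine-Gordon model in \cite{FS}. Bethe--Salpeter methods describe the two and three particle regions \cite{Sp,SZ,DE,CD}, and irreducible kernels with more particles are studied in \cite{IM}. The integrable models of \cite{Le} can have second sheet poles in the elastic amplitude, but they conserve the number of particles. For \emph{decaying} particles, the classical relativistic treatment \cite{Ve} is perturbative. Rigorous resonance theory is based on the complex dilations of \cite{AC,BCo,Si}, and covers nonrelativistic matter coupled to a field with an ultraviolet cutoff \cite{BFS}. We know of no published proof that a particle of a Wightman theory dissolves into the continuum under a nonlinear local interaction.

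There are two difficulties. The first is that in infinite volume there is no fixed Hilbert space on which the interaction is a perturbation. We dilate instead the covariance of the gas of charges associated with \eqref{action}. We then expand to a large finite order in the lines crossing each integer time, using the decoupling parameters of Spencer \cite{Sp}. The result is a transfer operator on a fixed Banach space which is a \emph{bounded} perturbation of a multiplication operator. This works below any prescribed energy.

The second difficulty is that the usual golden rule coefficient, of order $\lambda^2$, may vanish, for instance when the decay needs heavier virtual particles. We show that the first coefficient which can be nonzero is a sum of squares, and then that it is generically positive. In perturbation theory the square structure is the cutting rule of \cite{Ve}. For classical nonlinear Klein--Gordon equations, semidefiniteness and generic positivity of golden rule coefficients of any order were proved in \cite{BC}. Here positivity follows from the signs of the energy denominators in the smallest graphs which describe a decay.

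\section{Statement of the main result}

The set of thresholds is $\mathcal T=\{\nu\cdot m:\nu\in\mathbb N_0^d,\ |\nu|\ge2\}$. We make the following hypotheses.
\begin{itemize}
\item[(H1)] $0<m_1<\dots<m_d$, and no $m_s$ belongs to $\mathcal T$.
\item[(H2)] $V(u)=\sum_qc_qe^{iq\cdot u}$ is a real valued finite sum with $|q_s|\le q_*$ for all $s$. Here $q_*>0$ is the constant of Lemma \ref{stab}, which depends only on $d$.
\end{itemize}
Let $\mu_C$ be the Gaussian measure with covariances $C_s=(-\Delta+m_s^2)^{-1}$. Wick ordering always refers to $\mu_C$. For a square $\Lambda$ set
\[
d\mu_\Lambda=Z_\Lambda^{-1}\exp\Big(-\lambda\int_\Lambda:\!V(\Phi)\!:dx\Big)d\mu_C .
\]
In a Wightman theory with unique vacuum $\Omega$ and a mass gap, we can write
\begin{equation}\label{fiber}
\Omega^\perp=L^2(\R,d\vartheta;\mathcal H_0),\qquad H=\M\cosh\vartheta,\qquad P=\M\sinh\vartheta ,
\end{equation}
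with boosts acting by translation in $\vartheta$. The mass operator $\M$ acts in the rest frame space $\mathcal H_0$. Its eigenvectors are the stable particles.

Fix $E_*>m_d$, and fix $\delta>0$ small compared with the distances of the $m_s$ from each other and from $\mathcal T$. Set
\[
J=\{E\in(0,E_*):\operatorname{dist}(E,\mathcal T)>\delta\}.
\]

\begin{theorem}\label{poles}
Assume (H1)--(H2). There are $\lambda_0>0$ and functions $z_s(\lambda)$, holomorphic for $|\lambda|<\lambda_0$ and with $z_s(0)=m_s$, such that the following holds for real $|\lambda|<\lambda_0$.
\begin{itemize}
\item[(i)] As $\Lambda\to\R^2$, the moments of $\mu_\Lambda$ converge to the Schwinger functions of a Wightman theory with unique vacuum and a mass gap.
\item[(ii)] For $\Psi,\Psi'$ in a total subset of $\mathcal H_0$, the function $\langle\Psi,(\M-E)^{-1}\Psi'\rangle$ continues from $\Im E>0$ to a neighborhood of $J$. Its only possible singularities there are simple poles at the $z_s(\lambda)$, and $\Im z_s(\lambda)\le0$.
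\item[(iii)] Those $z_s(\lambda)$ which are real are simple eigenvalues of $\M$. The rest of the spectrum in $J$ is absolutely continuous.
\item[(iv)] If $\Im z_s\not\equiv0$ on the real axis, there is a unit vector $\Psi\in\mathcal H_0$, created by $\Phi_s$ from the vacuum, such that, as $\lambda\to0$,
\begin{equation}\label{decay}
\sup_{t\ge0}\big|\langle\Psi,e^{-it\M}\Psi\rangle-e^{-itz_s(\lambda)}\big|\le C|\lambda|\log(1/|\lambda|).
\end{equation}
The same bound holds for the total variation distance between the spectral measure of $\Psi$ and the Breit--Wigner law $\pi^{-1}\Im(z_s-E)^{-1}dE$.
\end{itemize}
\end{theorem}

Our main result decides which poles leave the real axis. We prescribe which fields meet at each interaction vertex, and with which parities. Let $\mathsf u_0=1$, $\mathsf u_1=\sin$, $\mathsf u_2=1-\cos$.
\begin{itemize}
\item[(H3)] For a set $\mathcal P\subset\{0,1,2\}^d$, a vector $g\in\R^{\mathcal P}$ and $0<\beta\le q_*$,
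\[
V(u)=\sum_{p\in\mathcal P}g_p\prod_{s=1}^d\mathsf u_{p_s}(\beta u_s).
\]
The fields do not split into two noninteracting groups: the graph which joins $s$ to $s'$ whenever $p_sp_{s'}\ne0$ for some $p\in\mathcal P$ is connected.
\end{itemize}
The \emph{charge} of $\nu\in\mathbb N_0^d$ is its class in $(\Z/2)^d$ modulo the span of $\mathcal P$. It is the quantum number associated with the sign changes of the fields which preserve every term of $V$. The charge of $\Phi_s$ is that of the unit vector $e_s$. An \emph{open channel} for $\Phi_s$ is a $\nu$ with the charge of $\Phi_s$ such that $|\nu|\ge2$ and $\nu\cdot m<m_s$.

\begin{theorem}\label{main}
Assume (H1) and (H3), and fix $s$.
\begin{itemize}
\item[(i)] If $\Phi_s$ has no open channel, then $z_s(\lambda)$ is real for all small real $\lambda$.
\item[(ii)] Suppose that $\Phi_s$ has an open channel and that no lighter field has the same charge. Then there are an integer $\kappa\ge1$ and $\beta_0>0$, independent of $g$, such that for $0<\beta<\beta_0$
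\begin{equation}\label{width}
\Im z_s(\lambda)=-\tfrac12\Gamma(g)\lambda^{2\kappa}+O(\lambda^{2\kappa+1}).
\end{equation}
Here $\Gamma$ is the nonnegative polynomial \eqref{FGR}, and it is not identically zero.
\end{itemize}
\end{theorem}

Thus in case (ii), for $g$ outside a proper algebraic set and all small $\lambda\ne0$, the theory has no stable particle of mass close to $m_s$, and \eqref{decay} holds with lifetime of order $\lambda^{-2\kappa}$.

\begin{remark}
The simplest example has fields $\phi,\chi$ with masses $m$ and $M>2m$, $M/m\notin\mathbb N$, and $V=\sin(\beta\chi)(1-\cos\beta\phi)$. Then $\kappa=1$, and for $M<4m$ formula \eqref{FGR} gives $\Gamma=\beta^6/(4M^2\sqrt{M^2-4m^2})$.
\end{remark}

\begin{remark}
Every value of $\kappa$ occurs. Set $\chi_1=\chi$, add fields $\chi_2,\dots,\chi_\kappa$ heavier than $\chi$, and take the vertices $\sin(\beta\chi_j)\sin(\beta\chi_{j+1})$ and $\sin(\beta\chi_\kappa)(1-\cos\beta\phi)$.
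\end{remark}

\begin{remark}
The number $\lambda_0$ depends on $V$, $m$, $E_*$ and $\delta$, and we say nothing about the spectrum near $\mathcal T$. If a lighter field has the charge of $\Phi_s$, the two mix. Theorem \ref{poles} still applies, but the sign argument of Section \ref{nondeg} does not.
\end{remark}

We close the section with some notation. By scaling we assume $m_1=20$, and we take $\delta\le1$. We write $x=(x^0,x^1)$, with $x^0$ the time. A \emph{box} $\Delta$ is a unit square of the lattice $\Z^2$, and $|\Delta-\Delta'|$ is the distance between centers. If $\delta(x)$ is the distance from $x$ to the boundary of its box, we set
\[
b(x)=\big(1+\log(1/\delta(x))\big)^{2/3},\qquad \rho(k)=(1+|k|)^{-1/2}\big(\log(e+|k|)\big)^{-2/3}.
\]
Notice that $e^{Cb}\in L^2(\Delta)$ for every $C$, that $\rho\le1$, and that $\rho\in L^2(\R)$.

\section{Existence of the theory and rest frame structure}

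For complex $|\theta|\le1/10$ we define
\begin{equation}\label{cov}
C_s^\theta(x)=C_s(x^0,e^\theta x^1)=\int\frac{dk}{2\pi}\,\frac{e^{ikx^1-|x^0|\mu_s(k)}}{2e^\theta\mu_s(k)},\qquad
\mu_s(k)=\sqrt{m_s^2+e^{-2\theta}k^2}.
\end{equation}
From $C_s(x)=K_0(m_s|x|)/2\pi$ and $m_s\ge20$ we get
\begin{equation}\label{covbound}
|C_s^\theta(x)|\le C(1+\log^+(1/|x|))e^{-15|x|},\qquad\Re\mu_s(k)\ge10+|k|/2 .
\end{equation}

A \emph{point charge} is a pair $a=(x,q)$, and $\int da$ means $-e^\theta\sum_qc_q\int dx$. Choose finitely many integer times $c$, called \emph{cuts}, each with a parameter $t_c$. Let $\tau(x,x')$ be the product of the $t_c$ over the cuts between $x$ and $x'$. The pair interaction and the Ursell functions are
\[
v(a,a')=\tau(x,x')\sum_sq_sq_s'C_s^\theta(x-x'),\qquad
\varphi_n=\sum_{G}\prod_{ij\in G}\big(e^{-v(a_i,a_j)}-1\big),
\]
where $G$ runs over connected graphs on $\{1,\dots,n\}$. For a union of boxes $S$ we set
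\begin{equation}\label{W}
W^S(h_1,\dots,h_r)=\sum_{n\ge1}\frac{\lambda^n}{n!}\int_{S^n}\varphi_n\prod_{l=1}^r\Big(\sum_{j=1}^nh_l(a_j)\Big)da_1\cdots da_n .
\end{equation}
Given an integer $N$, we measure functions of $t$ by
\[
\jet f=\sup_{0\le t_c\le1}\ \sum_{\alpha:\ \alpha_c\le N+1\ \forall c}\frac{2^{|\alpha|}}{\alpha!}|\partial^\alpha_tf(t)| .
\]
This norm is submultiplicative, and a product of $j$ distinct $t_c$ has norm $3^j$. The next lemma is proved in Appendix \ref{appcluster}.

\begin{lemma}\label{cluster}
For every $N$ there are $\lambda_0$ and $C$, independent of $\theta$, $S$ and the cuts, with the following property. Let the $h_l$ be independent of $t$, with $|h_l|\le b$, and let $h_1$ be supported in a box $\Delta$. Then the integrals in \eqref{W} converge absolutely, the series converges for complex $|\lambda|\le\lambda_0$, and
\[
\jet{W^S(h_1,\dots,h_r)}\le Cr^r|\lambda| .
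\]
If also $h_2$ is supported in a box $\Delta'$, the bound gains a factor $e^{-|\Delta-\Delta'|}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{poles}(i)]
Take $\theta=0$ and no cuts. For $|q|^2<4\pi$ the smeared Wick exponentials exist in every $L^p(\mu_C)$, $p<\infty$, and their moments are the integrals of $\exp(-\sum_{i<j}v(a_i,a_j))$; see \cite{Fr}. By Lemma \ref{stab} we may expand the exponential of the interaction. Gaussian integration then gives the cumulants of $\mu_\Lambda$:
\begin{equation}\label{cumulant}
\langle\Phi(f_1);\dots;\Phi(f_r)\rangle=\delta_{r2}\,(f_1,Cf_2)+W^\Lambda(h_{f_1},\dots,h_{f_r}),
\end{equation}
where $h_f(a)=iq\cdot(Cf)(x)$.

We split $h_{f_1}$ into boxes and apply Lemma \ref{cluster}. The cumulants converge as $\Lambda\to\R^2$, are bounded by $C^rr^r\prod_j\sup(1+|x|)^3|f_j|$, and cluster exponentially with rate $1$. The limit is Euclidean invariant, since each of its Taylor coefficients in $\lambda$ is. It inherits reflection positivity from symmetric $\Lambda$. These are the hypotheses of the reconstruction theorem \cite{OS}. Clustering gives $H\ge1$ on $\Omega^\perp$, and Lorentz invariance then gives $\M\ge1$.
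\end{proof}

Let $\mathcal D$ be the set of convolutions in $x^1$ of a function in $C_c^\infty(\{x^0>0\};\mathbb C^d)$ with a Gaussian. We use the norm $\|f\|=\sup e^{5|x|}|f(x)|$. In this norm $\mathcal D$ and $C_c^\infty(\{x^0>0\})$ have the same closure. For $f\in\mathcal D$, the function $f^\theta(x)=e^\theta f(x^0,e^\theta x^1)$ has finite norm and is holomorphic in $\theta$.

A \emph{monomial} is $F=\,:\!\Phi(f_1)\cdots\Phi(f_n)\!:$. Let $F^*$ be obtained by time reflection and complex conjugation, and let subscripts denote translations. For two monomials we consider the truncated expectation at zero momentum,
\begin{equation}\label{ST}
S_T=\int_\R\big\langle F^*_{(0,y)}\,;F'_{(T+1,0)}\big\rangle\,dy .
\end{equation}

\begin{lemma}\label{rest}
To each monomial with test functions in $\mathcal D$ there corresponds $\widehat F\in\mathcal H_0$, so that $S_T=\langle\widehat F,e^{-T\M}\widehat{F'}\rangle$ for $T\ge0$. These vectors are total in $\mathcal H_0$.
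\end{lemma}

\begin{proof}
First take test functions in $C_c^\infty(\{x^0>0\})$. Let $\Psi_F$ be the component in $\Omega^\perp$ of the Osterwalder--Schrader vector of $F$. The $\Psi_F$ are total in $\Omega^\perp$. We use the following fact \cite{FOS,KL}. If $L$ is the boost generator and $R_\alpha$ is a rotation by a sufficiently small angle of either sign, then $\Psi_F$ is in the domain of $e^{\alpha L}$, and $e^{\alpha L}\Psi_F=\Psi_{R_\alpha F}$.

In the representation \eqref{fiber}, $\Psi_F(\vartheta)$ is therefore holomorphic in a strip, and $\Psi_F(i\alpha)=\Psi_{R_{\pm\alpha}F}(0)$. If $\xi\in\mathcal H_0$ is orthogonal to all the $\Psi_F(0)$, then every $\langle\xi,\Psi_F(\vartheta)\rangle$ vanishes identically, so $\xi=0$. Hence the vectors
\[
\widehat F=(2\pi)^{1/2}\M^{-1/2}e^{-\M/2}\Psi_F(0)
\]
are total.

Decompose $\mathcal H_0$ over the spectrum of $\M$, with measure $d\sigma(E)$. The integrand of \eqref{ST} is the Fourier transform of
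\[
p\mapsto\int\langle\Psi_F,\Psi_{F'}\rangle\big(\operatorname{arsinh}(p/E),E\big)\,
\frac{e^{-(T+1)\sqrt{E^2+p^2}}}{\sqrt{E^2+p^2}}\,d\sigma(E).
\]
This function is continuous, because
\[
\int\sup_\vartheta|\Psi_F(\vartheta,E)|^2d\sigma(E)\le\|\Psi_F\|^2+\|L\Psi_F\|^2 .
\]
Its transform is integrable by clustering. Fourier inversion at $p=0$ gives the formula for $S_T$.

Finally, \eqref{cumulant} and Lemma \ref{cluster} give $|S_T|\le C\prod\|f_j\|\prod\|f_j'\|$. So $F\mapsto\widehat F$ extends by continuity to test functions in $\mathcal D$, and totality is preserved.
\end{proof}

\section{Reduction to a transfer operator}

\subsection{The space of states}

A \emph{sector} consists of a number $1\le r\le N$, of species $s_1,\dots,s_r$, and of a partition $\pi$ of $\{1,\dots,r\}$ with one marked block. Its momentum space is the set of $k\in\R^r$ whose entries sum to zero in each block. The marked block will describe the lines connected to $F$, and the other blocks the lines coming from vacuum fluctuations.

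Let $\mathfrak X$ be the Banach space of families $\psi$ of Borel functions, one on each momentum space, which are invariant under relabeling of $1,\dots,r$ and satisfy
\[
\|\psi\|=\sup|\psi(k)|\Big/\prod_i\rho(k_i)<\infty .
\]
Let $K^0$ be multiplication by $e^{-\mathcal E}$, where $\mathcal E=\sum_i\mu_{s_i}(k_i)$.

\begin{proposition}\label{transfer}
Fix $N$ and $|\theta|\le1/10$. There are operators $K(\zeta,\lambda)$ on $\mathfrak X$, holomorphic for $|\zeta|<2^{N+1}$ and $|\lambda|<\lambda_0$, with
\begin{equation}\label{Kbound}
\|K(\zeta,\lambda)-\zeta K^0\|\le C|\lambda|\qquad\text{for }|\zeta|\le2^N .
\end{equation}
For monomials $F,F'$ with test functions in $\mathcal D$, and for small $\zeta$,
\begin{equation}\label{renewal}
\sum_{T\ge0}\zeta^TS_T=Z+B\,(1-K)^{-1}A .
\end{equation}
Here $A\in\mathfrak X$, $B\in\mathfrak X^*$ and $Z\in\mathbb C$ are holomorphic on the same set as $K$. The vector $A$ does not depend on $F'$, and $B$ does not depend on $F$.
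\end{proposition}

\subsection{Cutting the graphs}

The identities of this subsection hold order by order in $\lambda$. Convergence is proved in the next one.

Place cuts at $1,\dots,T$, and replace each test function $f$ by $f^\theta$. Consider graphs on $F^*_{(0,y)}$, $F'_{(T+1,0)}$ and point charges $a_1,\dots,a_n$, built as follows.
\begin{itemize}
\item Every test function is the end of one line. The line leads to a point charge or to a test function of the other monomial.
\item A line carries $\tau C^\theta$, with a factor $iq$ where it ends on a point charge.
\item Two point charges may be joined by a bond $e^{-v}-1$.
\end{itemize}
Let $S_T(t)$ be the sum of the connected graphs, integrated with $(\lambda^n/n!)\,da_1\cdots da_n$ and $e^\theta dy$. For $\theta=0$, \eqref{cumulant} gives $S_T(1)=S_T$. The equality persists for real $\theta$ by a change of variables, and for complex $\theta$ by analyticity.

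For each cut write Taylor's formula as $f|_{t_c=1}=P_cf+R_cf$, where
\[
P_cf=\sum_{r\le N}\frac{\partial_{t_c}^rf|_{t_c=0}}{r!},\qquad
R_cf=\int_0^1\frac{(1-t_c)^N}{N!}\,\partial_{t_c}^{N+1}f\,dt_c .
\]
For $j$ distinct cuts,
\begin{equation}\label{rem}
|R_{c_1}\cdots R_{c_j}f|\le2^{-(N+1)j}\jet f .
\end{equation}
We have
\begin{equation}\label{sumI}
S_T=\sum_{I\subset\{1,\dots,T\}}\ \prod_{c\in I}P_c\prod_{c\notin I}R_c\ S_T(t).
\end{equation}

Fix $I\ne\emptyset$. Its cuts divide the plane into strips, the first and last being half planes. Expand the bonds between different strips in powers of $v$, so that they too become lines. The $P_c$ keep the graphs with at most $N$ lines over each $c\in I$, and set $t_c=1$ there. Summing the bonds inside the strips groups the point charges into clusters, each weighted by its Ursell function.

Insert \eqref{cov} for every line which meets a cut in $I$, and break the line at those cuts. An end piece, running from a cut $c$ to a point charge, is the \emph{half line}
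\begin{equation}\label{half}
\ell_{s,k}(a)=iq_s\,(2e^\theta\mu_s(k))^{-1/2}\,e^{-|x^0-c|\mu_s(k)}\,e^{\pm ikx^1}\,\tau .
\end{equation}
Here $\tau$ contains the parameters of the intervening cuts, and the sign distinguishes the two sides of the strip. If the line ends on a test function, $iq_s$ is replaced by integration against $f_s^\theta$. A middle piece, crossing a whole strip of width $j$, equals $e^{-j\mu_s(k)}\tau$.

Number the $r_c$ lines over each $c\in I$ in all possible ways, and divide by $r_c!$. Permuting parallel lines of the same species does not change the numbered graph, and this accounts for the factorials in the expansion of $e^{-v}$. After numbering, the clusters are distinguished by the lines attached to them, so the weight $\lambda^n/n!$ factorizes over clusters. Integration over the spatial position of a cluster gives a factor $2\pi\delta$ of its total momentum.

We obtain a sum of connected momentum space diagrams, with measure $dk/2\pi$ at each crossing of a cut in $I$. Their vertices are of three kinds.
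\begin{itemize}
\item[(a)] For any nonempty set of half lines of a strip $S$, the vertex
\[
W^S(\mathbf 1_{\{0\le x^1<1\}}\ell_1,\ell_2,\dots,\ell_r).
\]
The indicator removes the spatial translation which produced the $\delta$ function.
\item[(b)] The middle pieces, regarded as vertices with two legs.
\item[(c)] The vertex formed by $F^*$ and the clusters of the first strip $S$ attached directly to it, and the analogous vertex for $F'$. It is a sum over the partitions of its test functions and half lines into groups, each containing a test function. A group contributes $W^S$ of the corresponding $h_f$ and $\ell$. A group made of one test function and one half line contributes also their direct contraction.
\end{itemize}
The integral over $y$ gives the vertex of $F^*$ its $\delta$ function. Only the vertex of $F'$ has none.

\subsection{Proof of Proposition \ref{transfer}}

\emph{Bounds on the vertices.} We have $|x^0-c|\ge\delta(x)$ and
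\[
\log(e+|k|)\le b(x)^{3/2}\log(e+\delta(x)|k|).
\]
So, by \eqref{covbound}, the function \eqref{half} without $\tau$ is bounded by $C\rho(k)b(x)e^{-10|x^0-c|}$. On the row of boxes at distance $j$ from $c$, the factor $\tau$ is a fixed monomial of norm at most $3^j$. We split each half line into rows and apply Lemma \ref{cluster}. Since $\sum_j3^je^{-10j}<\infty$, a vertex $w$ of kind (a) satisfies
\begin{equation}\label{vertex}
\jet w\le C|\lambda|\prod_i\rho(k_i),
\end{equation}
uniformly in the width of the strip. Vertices of kinds (b) and (c) satisfy \eqref{vertex} without the factor $|\lambda|$. For (c) we use that $|h_f|\le Ce^{-5|x|}$, which is still summable over boxes after multiplication by $3^{|x^0|}$. At each order in $\lambda$, the same bounds on the half lines and the loop estimate below justify the exchanges of integrals made above.

\emph{The operators.} Consider the part of a diagram which lies before a cut in $I$. Each of its connected components reaches the cut, since otherwise it would be disconnected from $F'$. The components define a partition $\pi$ of the lines over the cut, and we mark the block connected to $F^*$. The sum of all such parts is thus a family $\psi$ as in the definition of $\mathfrak X$, multiplied by one $\delta$ function for each block.

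Adding a strip of width $j$ is a linear map $K_j$ on these families:
\begin{equation}\label{Kj}
(K_j\psi)_{r',s',\pi'}=\sum_{r,s,\pi}\frac1{r!}\sum_{\gamma}\int\psi_{r,s,\pi}\ \prod_{c\text{ inside}}R_c\prod_{X\in\gamma}w_X .
\end{equation}
Here $\gamma$ runs over the partitions of the $r+r'$ half lines of the strip, and $w_X$ is the sum of the vertices (a) and (b) with legs $X$. We require that each component of $\pi\vee\gamma$ reaches the later cut, and that the induced marked partition is $\pi'$.

To estimate the integral, choose a spanning tree in each component, with the blocks of $\pi$ and $\gamma$ as vertices and the $r$ lines as edges. The $\delta$ functions determine the momenta on the tree, with Jacobian $1$, and leave one $\delta$ function for each block of $\pi'$. On tree lines we use $\rho\le1$. Every other line carries the integrable factor $\rho^2$. The number of terms is bounded in terms of $N$.

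The terms containing only vertices (b) give $K^0$ if $j=1$. They vanish if $j\ge2$, because they have degree $r\le N$ in each interior $t_c$. Hence \eqref{rem} and \eqref{vertex} give
\[
\|K_j-\delta_{j1}K^0\|\le C|\lambda|\,2^{-(N+1)(j-1)} .
\]
In the same way the first strip, ending at the cut $j$, gives $A_j\in\mathfrak X$. The last strip, beginning at $T-j$, gives $B_j\in\mathfrak X^*$. Both have norm at most $C2^{-(N+1)j}$.

\emph{The term $I=\emptyset$.} Call it $Z_T$. The integrand of $S_T(t)$ is a sum over partitions of all the test functions into groups, with at least one group meeting both monomials. By Lemma \ref{cluster}, the norm of each group is bounded uniformly in $T$ and $y$. By the last claim of that lemma, the norm of a mixed group is $O(e^{-|y|})$, uniformly in $T$. This includes the direct contractions, whose norm is at most $C3^T\exp(-4\sqrt{T^2+y^2})$. Hence $|Z_T|\le C2^{-(N+1)T}$.

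Now \eqref{sumI} reads
\[
S_T=Z_T+\sum_{j+j_1+\dots+j_n+j'=T}B_{j'}K_{j_n}\cdots K_{j_1}A_j .
\]
All terms are holomorphic in $\lambda$, so this is an identity of functions. Setting $K=\sum\zeta^jK_j$, and defining $A,B,Z$ likewise, we obtain \eqref{Kbound} and \eqref{renewal}. \qed

\section{Poles of the resolvent}\label{secpoles}

We complete the proof of Theorem \ref{poles}. Take $\theta=i\eta$ with $\eta=1/(10E_*)$, and take $N$ with $2^N>e^{E_*+1}$. Since $\arg\mu_s\in[-\eta,0]$ and $\mu_s-m_s=e^{-2i\eta}k^2/(\mu_s+m_s)$, we have
\[
\mu_s(k)-m_s\in\mathcal C:=\{w:-2\eta\le\arg w\le-\eta\}\cup\{0\}.
\]
So $\mathcal E\in\mathcal T+\mathcal C$ in every sector with $r\ge2$. A sector with $r=1$ is one dimensional, and there $\mathcal E=m_s$.

Put $\varepsilon=\frac12\delta\sin\eta$ and
\[
\mathcal O=\{E:\ \Re E<E_*+1,\ |\Im E|<2,\ \operatorname{dist}(E,\mathcal T+\mathcal C)>\varepsilon\}.
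\]
This set contains the closed disc of radius $\varepsilon$ around each point of $J$. Let $\mathbb D_s$ be the disc around $m_s$.

In sectors with $r\ge2$, the quantity $|1-e^{E-\mathcal E}|$ is bounded below for $E\in\mathcal O$. This is clear if $\Re\mathcal E\ge E_*+2$. Otherwise $|\Im\mathcal E|\le1$, so that $|\Im(E-\mathcal E)|<3$ while $|E-\mathcal E|>\varepsilon$. By \eqref{Kbound}, for small $\lambda$ the operator $1-K(e^E,\lambda)$ is then invertible at all points of $\mathcal O$ at distance at least $\varepsilon/4$ from the masses.

On $\mathbb D_s$ we take the Schur complement with respect to the sector $r=1$, $s_1=s$. It is a scalar holomorphic function of the form $1-e^{E-m_s}+O(\lambda)$. By Rouch\'e's theorem it has exactly one zero $z_s(\lambda)$, which is simple and holomorphic in $\lambda$. At $z_s$ the inverse $(1-K)^{-1}$ has a simple pole with residue of rank one.

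Let $\mathcal G(E)$ be the right hand side of \eqref{renewal} at $\zeta=e^E$. By Lemma \ref{rest}, for real $\lambda$ and very negative $\Re E$,
\begin{equation}\label{phys}
\mathcal G(E)=\langle\widehat F,(1-e^{E-\M})^{-1}\widehat{F'}\rangle .
\end{equation}
This identity extends along the strip $\varepsilon<\Im E<2$, and from there vertically down to $J$. The difference $(1-e^{E-\M})^{-1}-(\M-E)^{-1}$ is holomorphic for $|\Im E|<2\pi$. This gives the continuation in (ii).

For $F=F'=\Phi_s(f)$ choose
\begin{equation}\label{f}
f(x)=f_0(x^0)f_1(x^1)\in\mathcal D,\qquad0\le f_0\in C_c^\infty(0,\tfrac12),\qquad\int f_0=\int f_1=1 .
\end{equation}
On $\mathbb D_s$ we have
\[
\mathcal G(E)=\frac{r(\lambda)}{z_s(\lambda)-E}+u(E,\lambda),
\]
with $r$ and $u$ holomorphic. For $\lambda=0$ we have $\mathcal G=S_0/(1-e^{E-m_s})$. So $r(0)=S_0|_{\lambda=0}>0$, and $u(\cdot,0)$ is real on the real axis. In particular the pole is present for small $\lambda$, and \eqref{phys} forces $\Im z_s\le0$. This proves (ii).

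By Stone's formula and the totality of the $\widehat F$, the spectrum in $J\setminus\{z_1,\dots,z_d\}$ is absolutely continuous. At a real $z_s$ the eigenprojection is given by the residue, which is nonzero and has rank one. This proves (iii).

If $\Im z_s\not\equiv0$, then $c|\lambda|^n\le|\Im z_s|\le C|\lambda|$ for some $n$ and small $\lambda$. For real $|E-m_s|\le\varepsilon/2$, the spectral density of $\Psi=\widehat F/\|\widehat F\|$ is
\[
\frac{\Im\mathcal G(E)}{\pi S_0}=\frac1\pi\Im\frac1{z_s-E}+O\Big(\frac{|\lambda|}{|z_s-E|}\Big).
\]
The error has integral $O(|\lambda|\log(1/|\lambda|))$. The Breit--Wigner law has mass $O(\lambda)$ outside this interval, and both measures have total mass $1$. This gives the bound in total variation, and \eqref{decay} follows by Fourier transform. \qed

\section{The Fermi golden rule}

We now assume (H3) and prove Theorem \ref{main}. Throughout, $F=F'=\Phi_s(f)$ with $f$ as in \eqref{f}.

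\subsection{Forbidden decays}

Apply to the variables $q$ in \eqref{W} a sign change which preserves all terms of $V$. We see that a vertex vanishes unless its legs have total charge zero. Hence $K$ preserves the total charge of a sector, and $A$ lies in the sectors with the charge of $\Phi_s$.

If there is no open channel, all thresholds of these sectors exceed $m_s+\delta$. The argument of Section \ref{secpoles}, restricted to these sectors, shows that $\mathcal G$ is meromorphic in the whole region $\Re E<m_s+\varepsilon$, $|\Im E|<2$. So \eqref{phys} holds also in the lower half of $\mathbb D_s$, and the pole $z_s$ is real. This proves (i).

\subsection{The first resonant order}

From now on we assume the hypotheses of (ii). We expand all bonds into lines and use the time ordered form of Feynman graphs.

A \emph{graph of order $n$} is a connected graph on ordered vertices $1,\dots,n$, with external legs and without lines from a vertex to itself. Lines and legs have species, and each vertex has a type $p\in\mathcal P$. At a vertex of type $p$, let $n_r$ be the number of lines and legs of species $r$. We require that $n_r=0$ if $p_r=0$, and that otherwise $n_r$ is positive with the parity of $p_r$. The vertex has the factor
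\begin{equation}\label{sign}
-g_p\prod_r(-1)^{(n_r-p_r)/2}\beta^{n_r}.
\end{equation}
The weight $w(G)$ is the product of these factors, divided by the factorials of the multiplicities of parallel lines of equal species. Charge is conserved at each vertex.

A \emph{decay graph} has one incoming leg of species $s$, and numbered outgoing legs which form an open channel.

\begin{lemma}
Decay graphs exist.
\end{lemma}

\begin{proof}
Let $\nu$ be an open channel. Choose $a_p\in\{2,3\}$ with $\sum_pa_pp\equiv e_s+\nu$ modulo $2$, and take $a_p$ vertices of type $p$. For each species $r$, consider the vertices with $p_r\ne0$; there are at least two. Attach to them the external legs of species $r$, and join every pair of them by a double line of that species. An even number of them now have the wrong parity. Pair these by single lines. The resulting graph is connected by (H3).
\end{proof}

We define $\kappa$ as the least order of a decay graph.

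Let $D(E)=\int e^{Ex^0}\langle\Phi_s(0);\Phi_s(x)\rangle dx$. Splitting its graphs at the lines of species $s$ which separate the two legs gives Dyson's identity of formal series,
\begin{equation}\label{dyson}
D(E)=\Big(m_s^2-E^2-\sum_{n\ge1}\lambda^n\Sigma_n(E)\Big)^{-1},\qquad\Sigma_n=\sum_Gw(G)I_G .
\end{equation}
Here $G$ runs over the graphs of order $n$ with an incoming and an outgoing leg of species $s$, and with no separating line of that species. Write each line by \eqref{cov} with $\theta=0$, and integrate over the time gaps between consecutive vertices. With $\omega=\sqrt{m_r^2+k^2}$ for a line of species $r$, this gives
\begin{equation}\label{TOPT}
I_G(E)=\int\prod_{\text{lines}}\frac{dk}{4\pi\omega}\ \prod_{i=1}^{n-1}\frac{2\pi\delta(\text{momentum at }i)}{\mathcal E_i-\sigma_iE}.
\end{equation}
In this formula $\mathcal E_i$ is the sum of the $\omega$ over the lines crossing the gap between $i$ and $i+1$. The number $\sigma_i$ is $1$ if the incoming leg is attached before the gap and the outgoing leg after it. It is $-1$ in the opposite case, and $0$ otherwise.

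\begin{lemma}\label{dysonlemma}
If $\beta$ is small, the $\Sigma_n$ with $n\le2\kappa$ continue through the upper half plane to holomorphic functions on $\mathbb D_s$, and
\[
m_s^2-z_s^2=\sum_{n\le2\kappa}\lambda^n\Sigma_n(z_s)+O(\lambda^{2\kappa+1}).
\]
\end{lemma}

\begin{proof}
Let $l(G)$ be the number of lines. In position space, $\sum_G2^{l(G)}|w(G)|I_G(0)$ is bounded by a constant times finitely many integrals of connected products of factors $e^{C\beta^2C_1(x_i-x_j)}-1$. It is therefore finite for $n\le2\kappa$ if $\beta$ is small, independently of $g$.

Rotate all momenta in \eqref{TOPT} by $e^{-i\eta}$. For $0<\Re E<1$ this does not change the integral. Let $E\in\mathcal O$ have $\Re E>0$ and lie outside the discs $\mathbb D_r$, $r\ne s$. Then the modulus of each rotated denominator is at least a constant times the unrotated $\mathcal E_i$. Thus $|I_G(E)|\le C2^{l(G)}I_G(0)$, which gives the continuation. For $E$ off the real axis the same bound holds without rotation.

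The Laplace transform of $T\mapsto S_T$, $T\in\R$, is $\alpha(E)D(E)$, where
\[
\alpha(E)=e^{-E}\Big(\int e^{-Ex^0}f_0(x^0)\,dx^0\Big)^2 .
\]
The function $\alpha$ has no zeros for $|\Im E|<2$, and decays rapidly in $\Im E$. At each order $n\le2\kappa$, Poisson summation gives
\[
\sum_{T\in\Z}e^{TE}S_T=\sum_{j\in\Z}(\alpha D)(E+2\pi ij),\qquad0<\Re E<1 .
\]
The terms with $T<0$, and those with $j\ne0$, sum to functions holomorphic for $\Re E>0$, $|\Im E|<2$. So, up to order $2\kappa$, the difference $\alpha^{-1}\mathcal G-D$ is holomorphic in $\mathbb D_s$. Now
\[
z_s=\oint_{\partial\mathbb D_s}E\,\alpha^{-1}\mathcal G\,dE\Big/\oint_{\partial\mathbb D_s}\alpha^{-1}\mathcal G\,dE .
\]
With an error $O(\lambda^{2\kappa+1})$, we can replace $\alpha^{-1}\mathcal G$ by \eqref{dyson} with the sum truncated at $2\kappa$. The quotient then becomes the zero of the truncated denominator.
\end{proof}

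Call a gap \emph{open} if $\sigma_i=1$ and the lines crossing it have total mass less than $m_s$. At the other gaps the denominator in \eqref{TOPT} is positive for real $E\in\mathbb D_s$. So graphs without open gaps contribute real terms.

\begin{lemma}\label{minimal}
Graphs in $\Sigma_n$ with $n<2\kappa$ have no open gap. For $n=2\kappa$ only the middle gap can be open. The graphs where it is open are exactly those obtained by joining a decay graph of order $\kappa$ to the mirror image of another one.
\end{lemma}

\begin{proof}
Consider the part of a graph before an open gap, and its component containing the incoming leg. The lines leaving this component have the charge of $\Phi_s$ and total mass less than $m_s$. There is at least one such line, by connectedness. There cannot be only one, since no lighter field has the charge of $\Phi_s$. So the component is a decay graph, and has at least $\kappa$ vertices. The same holds after the gap. This proves the first two claims and one half of the third.

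Conversely, join two decay graphs of order $\kappa$. If the result had a separating line of species $s$, that line would lie in one half, and would separate its incoming leg from all its outgoing legs. Cutting there would produce a smaller decay graph. So the joined graph occurs in $\Sigma_{2\kappa}$.
\end{proof}

For an open channel $\nu$ and outgoing momenta $k$ with zero sum, define the amplitude
\begin{equation}\label{amp}
\mathcal A_\nu(k)=\sum_Gw(G)I_G(m_s;k).
\end{equation}
The sum is over the decay graphs of order $\kappa$ with channel $\nu$. The integral $I_G$ is \eqref{TOPT} over the internal lines, with two conventions: each outgoing leg crosses all the gaps after its vertex, and $\sigma_i$ equals $1$ after the incoming leg is attached and $0$ before. By Lemma \ref{minimal} all denominators in \eqref{amp} are positive and bounded below. So $\mathcal A_\nu$ is real and continuous.

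Number the lines over the middle gap, within each species, and divide by $\nu!$. The contribution of the graphs in Lemma \ref{minimal} then factorizes into two amplitudes. By (H1), $\sum\omega_j$ has no critical point on the compact set where $\sum k_j=0$ and $\sum\omega_j=m_s$. The Plemelj formula therefore applies, and gives $\Im\Sigma_{2\kappa}(m_s)=m_s\Gamma$, with
\begin{equation}\label{FGR}
\Gamma=\frac1{2m_s}\sum_{\nu\text{ open}}\frac1{\nu!}\int\mathcal A_\nu(k)^2\,(2\pi)^2\,
\delta\Big(\sum k_j\Big)\,\delta\Big(\sum\omega_j-m_s\Big)\prod_{j=1}^{|\nu|}\frac{dk_j}{4\pi\omega_j}.
\end{equation}
For $n<2\kappa$, the function $\Sigma_n$ is real on the real axis in $\mathbb D_s$. Solving the equation of Lemma \ref{dysonlemma} order by order, we obtain \eqref{width}.

\subsection{Nondegeneracy}\label{nondeg}

It remains to show that $\Gamma\not\equiv0$. Fix a decay graph of order $\kappa$. Let $\nu$ be its channel, and let its weight be a multiple of $g^a\beta^n$. Fix $k$ on the energy shell of \eqref{FGR}.

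Consider all the graphs in \eqref{amp} whose weight is a multiple of $g^a\beta^n$. By \eqref{sign}, their coefficients all have the sign
\[
(-1)^{\kappa+(n-\sum_pa_p|p|)/2}.
\]
Their integrals are strictly positive, because all denominators are. So they cannot cancel.

Thus the coefficient of $g^a$ in $\mathcal A_\nu(k)$ is a convergent power series in $\beta$ which is not identically zero. It has no zeros in some interval $0<\beta<\beta_0$. For such $\beta$, $\mathcal A_\nu(k)$ is a nonzero polynomial in $g$. Wherever this polynomial does not vanish, \eqref{FGR} and continuity in $k$ give $\Gamma(g)>0$. This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Stability of the dilated gas}

For distinct points $x_1,\dots,x_n$ set $\xi_j=\min(1,\min_{i<j}|x_i-x_j|)$. Call a matrix $(\gamma_{ij})$ \emph{admissible} if it is a convex combination of indicator matrices of equivalence relations. Entrywise products of admissible matrices are admissible. The next lemma is a version of Onsager's electrostatic inequality; compare \cite{Fr}.

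\begin{lemma}\label{stab}
There is $q_*>0$, depending only on $d$ and with $dq_*^2<4\pi$, such that under (H2), for $|\theta|\le1/10$ and admissible $\gamma$,
\begin{equation}\label{onsager}
\Big|\exp\Big(-\sum_{i<j}\gamma_{ij}\,q_i\cdot C^\theta(x_i-x_j)q_j\Big)\Big|\le C^n\prod_j\xi_j^{-1/2}.
\end{equation}
If each $x_j$ ranges over a prescribed box, and $n_\Delta$ of them lie in $\Delta$, then
\begin{equation}\label{integral}
\int\prod_j\xi_j^{-1}\,dx\le C^n\prod_\Delta(n_\Delta!)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Passing to a subset of the points only increases the $\xi_j$. So it suffices to treat $\gamma_{ij}=1$, one species at a time.

The Fourier transform of $\Re C_s^\theta$ is $\Re\,(e^\theta(p_0^2+m_s^2)+e^{-\theta}p_1^2)^{-1}$. This is a positive symbol of order $-2$, uniformly in $\theta$ and $m_s\ge1$. A dyadic partition of unity gives $\Re C_s^\theta=\sum_{l\ge0}C^l$, with $C^l$ positive definite and $|C^l(x)|\le C(1+2^l|x|)^{-3}$.

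Let $X_l=\{j:\xi_j<2^{-l}\}$. The points outside $X_l$ are $2^{-l}$-separated. We bound $\sum_{i<j}q_iq_jC^l(x_i-x_j)$ from below in three parts.
\begin{itemize}
\item The pairs inside $X_l$ give at least $-Cq_*^2|X_l|$, by positive definiteness.
\item The pairs with exactly one point in $X_l$ give at least $-Cq_*^2|X_l|$, by separation.
\item For $j\notin X_l$, the pairs with $i<j$ and $i\notin X_l$ give at least $-Cq_*^2(2^l\xi_j)^{-1}$, by separation and $|x_i-x_j|\ge\xi_j$.
\end{itemize}
Summing over $l$ and over the species, we get the lower bound
\[
-C_0dq_*^2\sum_j(1+\log(1/\xi_j)),
\]
with $C_0$ an absolute constant. For $C_0dq_*^2\le1/2$ this gives \eqref{onsager}.

Let $\tilde n_\Delta$ count the points in $\Delta$ and its eight neighbors. For fixed earlier points, the set of $x_j\in\Delta$ with $\xi_j<r<1$ has measure at most $\pi\tilde n_\Delta r^2$. Hence $\int_\Delta\xi_j^{-1}dx_j\le C\tilde n_\Delta^{1/2}$. Integrate in the order $x_n,\dots,x_1$. Then \eqref{integral} follows from $\tilde n_\Delta^{n_\Delta}\le n_\Delta!\,e^{\tilde n_\Delta}$ and $\sum_\Delta\tilde n_\Delta\le9n$.
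\end{proof}

\section{Proof of Lemma \ref{cluster}}\label{appcluster}

We use two standard results.

The first is the forest formula \cite{BK,AR}. For pair interactions $U_e$ on a finite set, the connected part of $e^{-\sum U_e}$ equals
\[
\sum_{\mathsf T}\int\prod_{e\in\mathsf T}(-U_e)\,e^{-\sum\gamma_eU_e}\,dP_{\mathsf T}(\gamma).
\]
The sum is over spanning trees, and $P_{\mathsf T}$ is a probability measure on admissible matrices. Applied to the point charges, together with Lemma \ref{stab} and \eqref{covbound}, it shows that the integrals in \eqref{W} and their $t$ derivatives converge absolutely.

The second is the convergence criterion of \cite{KP}. Consider a gas of disjoint finite sets $Y$ of boxes, with activities bounded by $k(Y)$, and suppose that
\[
\sup_\Delta\sum_{Y\ni\Delta}k(Y)e^{|Y|}\le\epsilon\le1 .
\]
Then, in the cluster series for the logarithm of the partition function, the terms containing a given box have absolute sum at most $\epsilon$. This is a termwise bound, so it applies to activities in a commutative normed algebra.

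Let $S$ be finite and $|h|\le b$. Set $U=\sum_{i<j}v(a_i,a_j)$ and
\[
\Xi(h)=\sum_n\frac{\lambda^n}{n!}\int_{S^n}e^{-U+\sum_jh(a_j)}\,da_1\cdots da_n .
\]
Then $W^S=\partial_{w_1}\cdots\partial_{w_r}\log\Xi(\sum w_lh_l)|_{w=0}$. Apply the forest formula to the \emph{occupied boxes}, with $U_e$ the interaction between two boxes. This represents $\Xi$ as a gas of disjoint sets with activities
\[
\mathcal K(Y)=\sum_{n_\Delta\ge1}\prod_{\Delta\in Y}\frac{\lambda^{n_\Delta}}{n_\Delta!}\int da
\sum_{\mathsf T\text{ on }Y}\int dP_{\mathsf T}(\gamma)\prod_{e\in\mathsf T}(-U_e)\,e^{-U_\gamma+\sum_jh(a_j)} .
\]
In $U_\gamma$ the interactions between different boxes are multiplied by $\gamma$. For $0\le t_c\le1$ the matrix $\tau(x_i,x_j)$ is admissible, so \eqref{onsager} bounds $e^{-U_\gamma}$.

To estimate the $t$ derivatives we use Cauchy's inequality, with radii depending on the configuration. Put
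\[
\mathsf b=\sum_jb(x_j),\qquad\mathsf b_\Delta=\sum_{x_j\in\Delta}b(x_j),\qquad\mathsf b_c=\sum_jb(x_j)e^{-|x_j^0-c|},
\]
so that $\sum_c\mathsf b_c\le3\mathsf b$. Take complex $y_c$ with $|y_c|\le4/(1+\mathsf b_c)$.

For points in different boxes, $1+\log^+(1/|x-x'|)\le b(x)b(x')$. If $j$ cuts separate the points, then $5^{j-1}\le e^{2|x-x'|}$. Hence, by \eqref{covbound},
\begin{gather*}
|U_\gamma(t+y)-U_\gamma(t)|\le C\sum_c|y_c|\mathsf b_c^2\le C\mathsf b,\\
|U_{\Delta\Delta'}(t+y)|\le C\mathsf b_\Delta\mathsf b_{\Delta'}e^{-13|\Delta-\Delta'|}.
\end{gather*}
Let $\ell(\mathsf T)$ be the length of the tree, and $d_\Delta$ its degrees. We have $\mathsf b_\Delta^{d_\Delta}\le d_\Delta!\,e^{\mathsf b_\Delta}$ and $\prod_c(1+\mathsf b_c)^{N+1}\le e^{3(N+1)\mathsf b}$. So, when all $\alpha_c\le N+1$, the Taylor coefficient of order $\alpha$ of the integrand is bounded by
\[
4^{-|\alpha|}\,C^ne^{C\mathsf b}\prod_j\xi_j^{-1/2}\ e^{-13\ell(\mathsf T)}\prod_\Delta d_\Delta!\,.
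\]

The integrand depends on at most $\ell(\mathsf T)$ of the $t_c$. Summing over $\alpha$ with weight $2^{|\alpha|}$ therefore costs a factor $2^{\ell(\mathsf T)}$. By the Schwarz inequality and \eqref{integral}, the integral over positions gives $C^n\prod(n_\Delta!)^{1/4}$. Summing over $n_\Delta\ge1$ we find, for $|\lambda|\le1$,
\[
\jet{\mathcal K(Y)}\le(C|\lambda|)^{|Y|}\sum_{\mathsf T\text{ on }Y}e^{-12\ell(\mathsf T)}\prod_{\Delta\in Y}d_\Delta!\,.
\]
By Cayley's formula, the sum of $\prod d_\Delta!$ over the trees on $n$ labeled vertices is at most $C^n(n-1)!$. Summing over the positions of the boxes along the tree, we obtain for small $\lambda$
\[
\sup_\Delta\sum_{Y\ni\Delta}\jet{\mathcal K(Y)}\,e^{|Y|+\operatorname{diam}Y}\le C|\lambda| .
\]

Apply the convergence criterion with $k(Y)=\jet{\mathcal K(Y)}e^{\operatorname{diam}Y}$. The clusters containing $\Delta$ have total norm at most $C|\lambda|$. Those containing both $\Delta$ and $\Delta'$ have total norm at most $C|\lambda|e^{-|\Delta-\Delta'|}$. Only such clusters survive the derivatives in $w_1$ and $w_2$. Cauchy's inequality on $|w_l|\le1/r$ now proves the lemma for finite $S$.

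For general $S$, each Taylor coefficient in $\lambda$ is the limit of the finite volume ones, by dominated convergence. The bounds are uniform in $S$, so they pass to the limit after a slight reduction of $\lambda_0$. \qed

\end{document}
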